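# Endpoint geodesic restriction estimates for eigenfunctions on manifolds without conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed three-manifold without conjugate points, normalized Laplace eigenfunctions satisfy $\|e_\lambda\|_{L^2(\gamma)}\le C(\lambda/\log\lambda)^{1/2}$, uniformly over unit geodesic segments $\gamma$. An improvement at this endpoint was known only in constant curvature. Blair–Sogge and Zhang posed the case of variable nonpositive curvature as an open problem. On surfaces, the same proof raises the logarithmic gain in the critical $L^4$ estimate from $(\log\lambda)^{-1/4}$ to $(\log\lambda)^{-1/2}$. We also obtain optimal bounds for spectral windows of width $1/\log\lambda$, both for geodesics in Anosov manifolds and for curves of nonvanishing curvature.

## 1. Introduction

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n\in\{2,3\}$. Let $P=\sqrt{-\Delta}$, and let $Pe_\lambda=\lambda e_\lambda$ with $\|e_\lambda\|_{L^2(M)}=1$ and $\lambda\ge2$. Throughout,
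$$p=2\quad\text{if } n=3,\qquad p=4\quad\text{if } n=2.$$
For unit geodesic segments $\gamma$ there is the universal endpoint estimate
$$\|e_\lambda\|_{L^p(\gamma)}\le C\lambda^{(n-1)/4}.\tag{1.1}$$
For $n=2$ it is due to Burq–Gérard–Tzvetkov [BGT] and Hu [Hu], and for $n=3$ to Chen–Sogge [CS]. Wang and Zhang [WZ] extended the latter to totally geodesic submanifolds of codimension two, and to curves of nonvanishing geodesic curvature. For arbitrary smooth curves in dimension three it can fail [WZ2].

### Previous results

In nonpositive curvature, Chen [Ch] gained a factor $(\log\lambda)^{-1/2}$ over the universal bounds for all exponents strictly larger than $p$. This matches Bérard's gain for the sup norm [Bé]. At the endpoint the best results were as follows.

* For $n=3$, Chen–Sogge [CS] proved $o(\lambda^{1/2})$ in *constant* nonpositive curvature. In *constant* negative curvature, Blair [Bl] obtained a logarithmic gain, and Zhang [Z1] obtained the gain $(\log\lambda)^{-1/2}$. Variable nonpositive curvature is stated as an open problem in [BS] and [Z1]. We know of no earlier improvement of (1.1) for general negatively curved three-manifolds.
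* For $n=2$ and general nonpositive curvature, the best gain was $(\log\lambda)^{-1/4}$, due to Blair–Sogge [BS] in $L^2(\gamma)$ and Blair [Bl] in $L^4(\gamma)$. See also [XZ] for hyperbolic surfaces and [Pa] for curved $\gamma$.

For norms over the whole manifold, Zhang [Z2] recently obtained sharp logarithmic gains in the absence of conjugate points.

### New results

**Theorem 1.** *If $M$ has no conjugate points, then*
$$\sup_\gamma\|e_\lambda\|_{L^p(\gamma)}\le C\,\frac{\lambda^{(n-1)/4}}{\sqrt{\log\lambda}},$$
*where the supremum is over unit geodesic segments. In particular this holds in nonpositive sectional curvature.*

Let $\Pi_\lambda=\mathbf 1_{[\lambda,\lambda+1/\log\lambda]}(P)$.

**Theorem 2.** *The bound*
$$\|\Pi_\lambda\|_{L^2(M)\to L^p(\gamma)}\le C\lambda^{(n-1)/4}(\log\lambda)^{-1/2}$$
*holds in each of the following cases.*

*(a) $M$ has no conjugate points, and $\gamma$ is a fixed smooth compact arc with nowhere vanishing geodesic curvature.*

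*(b) The geodesic flow is Anosov (for example, $M$ has negative curvature), and $\gamma$ is a unit geodesic segment. Here $C$ is independent of $\gamma$.*

*For every such $M$ and $\gamma$, the bound cannot be improved to little-$o$.*

**Corollary 3.** *If $M$ has no conjugate points, then, uniformly over unit geodesic segments,*
$$\int_{d(x,\gamma)\le\lambda^{-1/2}}|e_\lambda|^2\le \frac C{\log\lambda}.$$

In nonpositive curvature, [BS] gives $(\log\lambda)^{-1/2}$ for $n=2$ and $\log\log\lambda/\log\lambda$ for $n=3$.

We do not claim that Theorem 1 is optimal for individual eigenfunctions. It does go beyond what logarithmic windows can give. On $\mathbb R^2/2\pi\mathbb Z^2$, sum the exponentials with frequencies $(\lambda,k)$, where $\lambda\in\mathbb N$ and $|k|\le(\lambda/\log\lambda)^{1/2}$. Restricting to $x_2=0$ shows that $\Pi_\lambda$ gains at most $(\log\lambda)^{-1/4}$ there.

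### Method

Wang and Zhang [WZ] describe a direction at a codimension-two submanifold by its tangential part and an angle $\theta\in S^1$. In these coordinates the measure on the sphere has Jacobian one. They integrate out $\theta$ and compare what remains with an orthogonal projection, which avoids adding up the norms of borderline pieces.

We use similar coordinates for the long-time part of the wave kernel. That part is a sum of exponentially many operators with phases $d(\gamma(t),\alpha\gamma(s))$, where $\alpha$ is a deck transformation. In variable curvature we have no lower bound for the mixed derivatives of these phases, and we do not seek one. Where the mixed derivative vanishes, the squared amplitude is exactly the product of the two angular Jacobians (Lemma 6). The degenerate part is then controlled by a sum of projections onto oscillating functions, weighted by $d\theta$. Without conjugate points, each such function is assigned each angle essentially once (Lemma 7). Integrating out $\theta$ bounds the entire sum by a constant.

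This leaves returns that are almost tangent to $\gamma$, which force $\gamma$ to be almost periodic. If the return map expands strongly, they are summable. Otherwise we propagate for a longer time, adapted to the expansion rate. Orbit-dependent propagation times appear in other forms in [DJN] and [Bl2].

## 2. Conventions and quoted results

From now on $M$ has no conjugate points. This includes the Anosov case [Kl]. Let $\tilde M$ be the universal cover, $\Gamma$ the deck group, and $\Phi_r$ the geodesic flow on the unit tangent bundle with its Sasaki metric.

We multiply $g$ by a large constant and cover the curve by finitely many arcs. Thus we may assume that the injectivity radius is at least $100$, and that $\gamma:[0,1]\to\tilde M$ has unit speed and satisfies $d(\gamma(t),\gamma(s))\ge|t-s|/2$. Geodesics are extended to $\mathbb R$, and for them all constants will depend only on $(M,g)$. Fix a real $\varphi\in C_c^\infty((0,1))$ equal to $1$ on $[\frac14,\frac34]$. It suffices to estimate
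$$Ru(t)=\varphi(t)\,u(\gamma(t))$$
in $L^p(\mathbb R)$ for large $\lambda$. Put
$$\Lambda=\lambda^{(n-1)/2},\qquad T=c_0\log\lambda,\qquad \varepsilon=\lambda^{-1/100},\qquad\kappa=\varepsilon^3 .$$

We write $X\lessapprox Y$ if $X\le Ce^{CT}Y$ with $C$ independent of $\lambda$ and $c_0$. A quantity is *negligible* if it is $\lessapprox\lambda^{-\delta}$ for an absolute $\delta>0$. Only finitely many such bounds occur. We choose $c_0$ last, so small that every negligible quantity is bounded by a negative power of $\lambda$.

Fix $0\le\psi\in C_c^\infty((1,2))$ with $\int\psi=1$, and set $\hat\psi(\xi)=\int\psi(\tau)e^{-i\tau\xi}d\tau$. We use four known results.

**(Q1)** For the curves in Theorems 1 and 2, and uniformly for geodesics,
$$\|R\,\mathbf 1_{[\mu,\mu+1]}(P)\|_{2\to p}^2\le C(1+\mu)^{(n-1)/2}.$$
This follows from the bounds for smooth spectral multipliers by which (1.1) is proved in [BGT], [Hu], [CS] and [WZ, §3].

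**(Q2)** We have $\|\mathbf 1_{[\mu,\mu+1]}(P)\delta_x\|_2\le C(1+\mu)^{(n-1)/2}$. After the rescaling above, the kernel of $\hat\psi(P-\lambda)$ is
$$\Lambda e^{i\lambda d(x,y)}b_\lambda(x,y)+O(\lambda^{-\infty}),$$
where $b_\lambda$ is bounded in $C^\infty$ and supported in $\frac12\le d\le3$. See [So, §4.2 and Lemma 5.1.3].

**(Q3)** Let $A(r)$ be the normal Jacobi tensor along a geodesic with $A(0)=0$ and $A'(0)=I$. If there are no conjugate points and the curvature is at least $-k^2$, then $\|A'A^{-1}\|\le k\coth(kr)$ for $r>0$. See [Gr], [Eb].

**(Q4)** If a real polynomial $f$ of degree at most $N$ has a nonconstant coefficient of modulus at least $B$, then
$$\Big|\int_{[0,1]^k}e^{if}\Big|\le C_{k,N}B^{-1/N}.$$
See [CCW, §7].

## 3. Jacobi fields

For $x\in\tilde M$, write $y=\exp_x(r\omega)$. These are global polar coordinates, with metric $dr^2+|A\,d\omega|^2$. Put
$$a(x,y)=(\det A)^{-1/2}.$$
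By conservation of the Wronskian, exchanging $x$ and $y$ replaces $A$ by $A^*$. So $a$ is symmetric. Write $A^{-*}=(A^*)^{-1}$, and let $Z$ be the Hessian of $d(\cdot,y)$ at $x$, restricted to $\omega^\perp$.

The next lemma is essentially classical. For the bound on $A^{-1}$, compare [Bo].

**Lemma 4.** *For $r\ge\frac12$:*

*(a) $\|Z\|\le C$ and $\partial_rZ=-A^{-1}A^{-*}$.*

*(b) $\|A^{-1}\|+a+|\partial_r\log a|\le C$, and $\int_{1/2}^\infty a^4\,dr\le C$.*

*(c) $\|D\Phi_r(x,\omega)\|\le Ca^{-2}$.*

*Proof.* The bound on $Z$ is (Q3) for the reversed geodesic. Let $B$ be the Jacobi tensor with $B(0)=I$ and $B'(0)=0$. The Jacobi field with $J(0)=v$ and $J(r)=0$ has $J'(0)=-Zv$, so $Z=A^{-1}B$. Since $A'A^{-1}$ is symmetric and $A^*B'-A'^*B=-I$, differentiation gives (a).

Integrating the trace in (a) gives $\int_{1/2}^\infty\|A^{-1}\|^2dr\le C$. By (Q3), both $\log\|A^{-1}\|$ and $\log a$ are uniformly Lipschitz in $r$. Hence $\|A^{-1}\|\le C$. Also $a^4\le\|A^{-1}\|^{2(n-1)}$, which proves (b).

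The differential $D\Phi_r$ preserves the flow direction, and its normal blocks are $A,A',B,B'$. We have $B=AZ$ and $B'=A'Z-A^{-*}$, so $\|D\Phi_r\|\le C\|A\|$. Finally, $\|A\|\le\|A^{-1}\|^{n-2}\det A\le Ca^{-2}$. ∎

By Gronwall's inequality, derivatives of $\Phi_r$ of each fixed order are $\lessapprox1$ for $|r|\le20T$. Since $A^{-1}$ is bounded, the inverse function theorem gives the same bound for the derivatives of $d$, $\omega$ and $a$ in $(x,y)$, when $\frac12\le d(x,y)\le20T$. We use these bounds without further comment.

## 4. Spherical waves and a first reduction

Let
$$H=\frac{-\Delta-\lambda^2}{2\lambda},\qquad U(\tau)=e^{-i\tau H},\qquad S=\hat\psi(H),\qquad \|u\|_{\mathcal H}=\|u\|_2+\|Hu\|_2 .$$
The group $U$ preserves $\|\cdot\|_{\mathcal H}$ and fixes $e_\lambda$. We have
$$\sum_{j\ge0}(1+j)^{(n-1)/2}\big(1+|j^2-\lambda^2|/\lambda\big)^{-2}\le C\Lambda .$$
So (Q1) and Cauchy–Schwarz give
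$$\|Ru\|_p\le C\Lambda^{1/2}\|u\|_{\mathcal H},\qquad \|RS^*\|_{2\to p}\le C\Lambda^{1/2}.\tag{4.1}$$

For $\beta(r,\omega)$ compactly supported in $r>0$, let $W_x[\beta]$ be the function on $M$ obtained by summing $a\beta e^{i\lambda r}$ over $\Gamma$. Write $\beta^\tau(r,\omega)=\beta(r-\tau,\omega)$.

For $\mu\ge0$, the mean value theorem gives
$$\Big|\hat\psi\Big(\frac{\mu^2-\lambda^2}{2\lambda}\Big)-\hat\psi(\mu-\lambda)\Big|\le C_N\lambda^{-1}(1+|\mu-\lambda|)^{-N}.$$
Hence, by (Q2),
$$S\delta_x=\Lambda W_x[\beta_x]+O_{L^2}(\Lambda/\lambda).\tag{4.2}$$
Here $\beta_x=b_\lambda/a$ is uniformly smooth in $(x,r,\omega)$ and supported in $\frac12\le r\le3$.

**Lemma 5.** *Let $\Omega\subset S_x\tilde M$ be a cap or the whole sphere, and let $\tau_0\lessapprox1$. Suppose that the derivatives of $\Phi_r$ of each fixed order are $\lessapprox1$ on $\Omega$ for $0\le r\le\tau_0+3$. If $\beta$ is supported in $[\frac12,3]\times\Omega$, then*
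$$\|U(\tau)W_x[\beta]-W_x[\beta^\tau]\|_{\mathcal H}\lessapprox\lambda^{-1}\|\beta\|_{C^4}\qquad(0\le\tau\le\tau_0).$$

*Proof.* Since $\Delta r=-2\partial_r\log a$, every smooth $b$ supported in $r>0$ satisfies
$$H(abe^{i\lambda r})=\Big(-ia\,\partial_rb-\frac1{2\lambda}\Delta(ab)\Big)e^{i\lambda r}.\tag{4.3}$$
Therefore
$$(i\partial_\tau-H)(a\beta^\tau e^{i\lambda r})=E_\tau:=\frac1{2\lambda}\Delta(a\beta^\tau)e^{i\lambda r}.$$
On the support, the polar metric, its inverse, $a^{\pm1}$ and their derivatives are $\lessapprox1$, by the hypothesis and Lemma 4(b). Apply (4.3) again with $b=a^{-1}\Delta(a\beta^\tau)$. This gives
$$|E_\tau|+|HE_\tau|\lessapprox\lambda^{-1}\|\beta\|_{C^4}.$$
The support lies in the image of $[\frac12,3]\times\Omega$ under a map with Lipschitz constant $\lessapprox1$. It is therefore covered by $\lessapprox1$ unit balls, so the bound survives summation over $\Gamma$. Duhamel's formula in $\mathcal H$ finishes the proof. ∎

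Let $G_\tau=RS^*U(\tau)SR^*$. Then $G_{-\tau}=G_\tau^*$, and $\|G_\tau\|_{p'\to p}\le C\Lambda$ by (4.1). With $\mathcal M=T^{-1}\int_0^TU(\tau)d\tau$, we have
$$(RS^*\mathcal M)(RS^*\mathcal M)^*=\frac1T\int_{-T}^T\Big(1-\frac{|\tau|}T\Big)G_\tau\,d\tau .\tag{4.4}$$

For $10\le\tau\le T$, insert (4.2) into $G_\tau$, write $S^*U(\tau)=\int\psi(\tau')U(\tau-\tau')d\tau'$, and apply Lemma 5 to the whole sphere. By (4.1), both errors contribute $\lessapprox\Lambda^{3/2}/\lambda\le\Lambda\lambda^{-1/2}$ to the operator norm. Thus, up to a negligible error, $\Lambda^{-1}\int_{10}^T(1-\tau/T)G_\tau d\tau$ is the operator $\mathcal K$ with kernel
$$\sum_{\alpha\in\Gamma_T}\chi_\alpha(t,s)\,a_\alpha(t,s)\,e^{i\lambda d_\alpha(t,s)}.\tag{4.5}$$
Here
$$d_\alpha=d(\gamma(t),\alpha\gamma(s)),\qquad a_\alpha=a(\gamma(t),\alpha\gamma(s)),$$
and $\Gamma_T=\{\alpha\ne1:d_\alpha(0,0)\le T+4\}$. By volume comparison, $\#\Gamma_T\lessapprox1$.

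The functions $\chi_\alpha$ are supported in $(0,1)^2$ and satisfy $|\nabla\chi_\alpha|\lessapprox1$. They also satisfy $|\chi_\alpha|\le C$, because only times with $|\tau-d_\alpha|\le2$ contribute.

For small $c_0$, the multiplier $S^*\mathcal M$ has modulus at least $\frac12$ on the spectral window of $\Pi_\lambda$. Let $Q$ be the identity, or any real Fourier multiplier on $\mathbb R$ whose kernel has bounded $L^1$ norm. Then (4.4) gives
$$\|QR\,\Pi_\lambda\|_{2\to p}^2\le\frac{C\Lambda}T\big(1+\|Q\mathcal K\|_{p'\to p}\big).\tag{4.6}$$

## 5. Transversal returns

Put $x=\gamma(t)$ and $y=\alpha\gamma(s)$. Let $\omega$ be the direction at $x$ pointing to $y$, and $\omega'$ the direction at $y$ pointing to $x$. Let $v$ be the component of $\dot\gamma(t)$ orthogonal to $\omega$, and $w$ the component of $\alpha_*\dot\gamma(s)$ orthogonal to $\omega'$. By the definitions of $A$ and $Z$,
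$$\partial_s\omega=A^{-1}w,\qquad\partial_t\omega'=A^{-*}v,\qquad D_t\omega=-Zv.\tag{5.1}$$
The first variation formula is $\partial_td_\alpha=-\langle\dot\gamma,\omega\rangle$. Differentiating it gives
$$\partial_t\partial_sd_\alpha=-\langle v,A^{-1}w\rangle,\qquad\partial_t^2d_\alpha=\langle Zv,v\rangle-\langle D_t\dot\gamma,\omega\rangle.\tag{5.2}$$

When $n=3$ we use coordinates like those of [WZ]:
$$\omega=z\,\dot\gamma(t)+\sqrt{1-z^2}\,(\cos\theta\,N_1+\sin\theta\,N_2),$$
where $N_1,N_2$ is an orthonormal normal frame along $\gamma$. Thus $z=-\partial_td_\alpha$ and $\sqrt{1-z^2}=|v|$. Define the angle $\theta'$ of $\omega'$ about $\alpha\gamma$ in the same way.

**Lemma 6.** *If $n=3$ and $v,w\ne0$, then*
$$\big|\,a_\alpha^2-|\partial_s\theta|\,|\partial_t\theta'|\,\big|\le C\,\frac{|\partial_t\partial_sd_\alpha|}{|v||w|}.$$

*Proof.* Complete $e_1=v/|v|$ and $e_1'=w/|w|$ to orthonormal bases of $\omega^\perp$ and $\omega'^\perp$. Put $m_{jk}=\langle e_j,A^{-1}e_k'\rangle$. The circle of constant $z$ through $\omega$ has radius $|v|$ and tangent $e_2$. The analogous statement holds at $\omega'$. So (5.1) and (5.2) give
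$$|\partial_s\theta|=\frac{|w|}{|v|}|m_{21}|,\qquad|\partial_t\theta'|=\frac{|v|}{|w|}|m_{12}|,\qquad|\partial_t\partial_sd_\alpha|=|v||w||m_{11}|.$$
Now use $a_\alpha^2=|m_{11}m_{22}-m_{12}m_{21}|$ and $|m_{22}|\le C$. ∎

**Lemma 7.** *Let $n=3$. Fix $t$ and put*
$$\xi(y)=\big(\partial_td(\gamma(t),y),\ \partial_t^2d(\gamma(t),y)\big).$$
*Suppose that $y_1,y_2$ lie at distances in $[1,2T]$ from $\gamma(t)$, that both have $|v|\ge\kappa/2$, and that they have the same angle $\theta$. Then*
$$d(y_1,y_2)\lessapprox\kappa^{-3}|\xi(y_1)-\xi(y_2)|.$$

*Proof.* Let $\rho=|\xi(y_1)-\xi(y_2)|$, and let $(r_j,\omega_j)$ be the polar coordinates of $y_j$. Since $|z_1-z_2|\le\rho$ and the angles agree, $|\omega_1-\omega_2|\le C\rho/\kappa$.

Write $\xi_2(r,\omega)$ for the second component of $\xi$. Its $\omega$-derivative is $\lessapprox1$, so
$$|\xi_2(r_1,\omega_1)-\xi_2(r_2,\omega_1)|\lessapprox\rho/\kappa .$$
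By (5.2) and Lemma 4(a),
$$-\partial_r\xi_2(r,\omega_1)=|A^{-*}v|^2\ge C^{-1}e^{-CT}\kappa^2 .$$
Hence $|r_1-r_2|\lessapprox\rho/\kappa^3$. The exponential map has Lipschitz constant $\lessapprox1$ in this range, and the claim follows. ∎

If $\gamma$ is a geodesic, let $\mathcal T$ be the set of $\alpha\in\Gamma_T$ such that $\max(|v|,|w|)\le\varepsilon$ at some point of $[0,1]^2$. If $\gamma$ has nonvanishing curvature, let $\mathcal T=\emptyset$. Let $\mathcal K_{\mathcal T}$ be the part of (4.5) with $\alpha\in\mathcal T$.

**Proposition 8.** $\|\mathcal K-\mathcal K_{\mathcal T}\|_{p'\to p}\le C$.

*Proof.* We estimate $L^2\to L^2$ norms. Since $\#\Gamma_T\lessapprox1$, an error that is negligible uniformly in $\alpha$ remains negligible after summation. Let $m=\lceil\lambda^{1/10}\rceil$. For each $\alpha\notin\mathcal T$, divide $[0,1]^2$ into squares of side $1/m$.

**Step 1: small angles.** Suppose $h:[0,1]\to\mathbb R^n$ satisfies $|h''|\le L$, and $L\ge1\ge b>0$. Then
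$$\big|\{|h|\le4\kappa,\ |h'|\ge b\}\big|\le CL\kappa/b^2.\tag{5.3}$$
Indeed, split $[0,1]$ into $O(L/b)$ intervals of length at most $b/2L$. On each interval that meets the set, the component of $h$ in some fixed direction has derivative at least $b/2$. So each interval contributes $O(\kappa/b)$.

If $|v|\le2\kappa$, then $|h|\le4\kappa$ for one of $h=\omega\pm\dot\gamma(t)$. If $\gamma$ is a geodesic, then $|w|>\varepsilon$ at such a point, so
$$|\partial_sh|=|A^{-1}w|\ge C^{-1}e^{-CT}\varepsilon .$$
If $\gamma$ is curved, then $|D_th|=|-Zv\pm D_t\dot\gamma|\ge C^{-1}$ at such a point. Apply (5.3) in $s$ in the first case, and in $t$, using a parallel frame, in the second. The same argument applies to $w$.

It follows that $\{\min(|v|,|w|)\le2\kappa\}$ has measure $\lessapprox\kappa/\varepsilon^2=\varepsilon$. The functions $|v|$ and $|w|$ vary by $o(\kappa)$ on each square. So the squares that contain a point with $\min(|v|,|w|)<\kappa$ contribute a negligible Hilbert–Schmidt norm. We discard them.

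**Step 2: oscillatory squares.** On a remaining square with lower left corner $(t_0,s_0)$, Taylor's formula gives
$$\lambda d_\alpha(t_0+X/m,s_0+Y/m)=f(X,Y)+O(e^{CT}\lambda^{-1/10}),$$
where $f$ is the Taylor polynomial of degree $10$. The amplitude is constant up to $O(e^{CT}/m)$. Call the square *oscillatory* if some coefficient of $X^jY^k$ with $j,k\ge1$ has modulus at least $m$. Otherwise call it *flat*.

Let $V$ be the operator on $L^2[0,1]$ with kernel $e^{if}$. For an oscillatory square, (Q4) gives
$$\|V\|^4\le\operatorname{tr}(V^*V)^2=\int_{[0,1]^4}e^{i(f(X,Y)-f(X',Y)-f(X,Y')+f(X',Y'))}\le Cm^{-1/10}.$$
So the corresponding block has norm at most $1/m$ times a negligible quantity. The norm of an $m\times m$ block matrix is at most $m$ times the largest block norm. Hence the oscillatory squares are negligible in total.

On a flat square, $|\partial_t^j\partial_s^kd_\alpha(t_0,s_0)|\le Cm^{j+k+1}/\lambda$ for $j,k\ge1$ and $j+k\le10$. By Taylor's formula, throughout the square,
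$$|\partial_t\partial_sd_\alpha|\lessapprox\lambda^{-7/10},\qquad|\partial_t^2\partial_sd_\alpha|+|\partial_t\partial_s^2d_\alpha|\lessapprox\lambda^{-3/5}.\tag{5.4}$$

If $n=2$, then $|\partial_t\partial_sd_\alpha|=|v||w|/A\ge C^{-1}e^{-CT}\kappa^2$, so there are no flat squares. The $L^2$ norm of $\mathcal K-\mathcal K_{\mathcal T}$ is then negligible, and its kernel is $\lessapprox1$. Interpolation gives the $L^{4/3}\to L^4$ bound. From now on $n=3$.

**Step 3: flat squares as sums of rank-one operators.** Divide the flat squares into cells $\sigma=(\alpha,I,J)$, where $|I|=|J|=\eta:=m^{-2}$. Let $t_I$ and $s_J$ be the left endpoints. By (5.4), on each cell
$$\lambda\,\big|d_\alpha(t,s)-d_\alpha(t,s_J)-d_\alpha(t_I,s)+d_\alpha(t_I,s_J)\big|\lessapprox\lambda^{3/10}\eta^2\le\lambda^{-1/10}.$$
Define unit vectors in $L^2(\mathbb R)$ and weights by
$$u_\sigma=\eta^{-1/2}\mathbf 1_Ie^{i\lambda d_\alpha(\cdot,s_J)},\qquad u'_\sigma=\eta^{-1/2}\mathbf 1_Je^{-i\lambda d_\alpha(t_I,\cdot)},$$
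$$\mu_\sigma=\eta\,|\partial_s\theta(t_I,s_J)|,\qquad\mu'_\sigma=\eta\,|\partial_t\theta'(t_I,s_J)| .$$
By Lemma 6 and (5.4), $a_\alpha$ differs negligibly from $\eta^{-1}(\mu_\sigma\mu'_\sigma)^{1/2}$ on the cell. So, up to a pointwise negligible kernel, the flat part is the operator
$$h\longmapsto\sum_\sigma c_\sigma(\mu_\sigma\mu'_\sigma)^{1/2}\langle h,u'_\sigma\rangle\,u_\sigma,\qquad|c_\sigma|\le C.$$
By Cauchy–Schwarz, it suffices to prove
$$\sum_\sigma\mu_\sigma|\langle h,u_\sigma\rangle|^2\le C\|h\|_2^2\tag{5.5}$$
and its primed version. The two proofs are identical, with the roles of $t$ and $s$ exchanged.

**Step 4: integrating out the angle.** Apply Schur's test to the Gram matrix $(\mu_\sigma\mu_{\sigma_0})^{1/2}\langle u_\sigma,u_{\sigma_0}\rangle$, with test vector $(\mu_\sigma^{1/2})$. This reduces (5.5) to
$$\sum_\sigma\mu_\sigma|\langle u_\sigma,u_{\sigma_0}\rangle|\le C\qquad\text{for every }\sigma_0.\tag{5.6}$$
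Only cells with the same interval $I$ as $\sigma_0$ contribute. There are $\lessapprox1/\eta$ of them. Since $|v|\ge\kappa$, we have $|\partial_s^j\theta|\lessapprox\kappa^{-j}$ for $j=1,2$. So their total weight is $\lessapprox1/\kappa$. Take $\xi$ from Lemma 7 with $t=t_I$, and put $\xi_\sigma=\xi(\alpha\gamma(s_J))$.

Suppose first that $|\xi_\sigma-\xi_{\sigma_0}|\ge\eta^2$. Rescale $I$ to $[0,1]$. The phase of $u_\sigma\bar u_{\sigma_0}$ then equals its Taylor polynomial of degree $5$, up to an error $\lessapprox\lambda\eta^6\le\lambda^{-1/5}$. The linear or quadratic coefficient has modulus at least $C^{-1}\lambda\eta^4\ge C^{-1}\lambda^{1/5}$. By (Q4),
$$|\langle u_\sigma,u_{\sigma_0}\rangle|\lessapprox\lambda^{-1/25}.$$
These cells contribute $\lessapprox\kappa^{-1}\lambda^{-1/25}=\lambda^{-1/100}$ to (5.6).

Let $\mathcal N$ be the set of remaining cells. For $\sigma=(\alpha,I,J)\in\mathcal N$ and every $s\in J$, (5.4) gives $|\xi(\alpha\gamma(s))-\xi_{\sigma_0}|\le2\eta^2$. Consider the arcs
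$$\Theta_\sigma=\{\theta(t_I,s):s\in J\}\subset S^1,\qquad\sigma\in\mathcal N .$$
Suppose two of them share a value, attained at $\alpha_1\gamma(s_1)$ and $\alpha_2\gamma(s_2)$. By Lemma 7, these points are at distance $\lessapprox\kappa^{-3}\eta^2$, hence at distance at most $\eta$. This forces $\alpha_1=\alpha_2$ and $|s_1-s_2|\le2\eta$.

Thus the arcs $\Theta_\sigma$ have bounded overlap. By Taylor's formula, $|\Theta_\sigma|\ge\mu_\sigma-Ce^{CT}\kappa^{-2}\eta^2$. Therefore
$$\sum_{\sigma\in\mathcal N}\mu_\sigma\le C\int_{S^1}d\theta+Ce^{CT}\kappa^{-2}\eta\le C .$$
This proves (5.6). ∎

Proposition 8 and (4.6) prove the upper bound in Theorem 2(a). They also prove the bounds in Theorems 1 and 2(b) whenever $\mathcal T=\emptyset$.

## 6. Tangential returns

Now let $\gamma$ be a geodesic with $\mathcal T\neq\emptyset$. Put $\mathfrak a(r)=a(\gamma(0),\gamma(r))$.

Let $\alpha\in\mathcal T$, and choose $(t,s)$ with $|v|,|w|\le\varepsilon$. Follow the connecting geodesic from $\gamma(t)$. We find that $\alpha_*\dot\gamma(s)$ is at distance $\lessapprox\varepsilon$ from $\dot\gamma(t')$ or $-\dot\gamma(t')$, where $t'=t\pm d_\alpha(t,s)$. In the second case $\alpha$ would move the point $\gamma((s+t')/2)$ a negligible distance, which is impossible. So, with $\ell_\alpha=t'-s$, we have $|\ell_\alpha|\le2T$ and
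$$d\big(\alpha_*\dot\gamma(\rho),\dot\gamma(\rho+\ell_\alpha)\big)\lessapprox\varepsilon\qquad(|\rho|\le10T).\tag{6.1}$$
In particular, $|v|\lessapprox\varepsilon$ on all of $[0,1]^2$. Nontrivial deck transformations move points by at least $200$. Hence the numbers $\ell_\alpha$, together with $0$, are $100$-separated.

By (6.1), the symmetry of $a$, and Lemma 4(b), we have $a_\alpha\le C\mathfrak a(|\ell_\alpha|)$ up to a negligible error. When $\ell_\alpha<0$, use $a_\alpha=a(\alpha^{-1}\gamma(t),\gamma(s))$ here. Consequently
$$\|\mathcal K_{\mathcal T}\|_{p'\to p}\le C\sum_{\alpha\in\mathcal T}\mathfrak a(|\ell_\alpha|)+o(1).\tag{6.2}$$

If the flow is Anosov, then $\|D\Phi_r\|$ grows exponentially, uniformly in the initial point. By Lemma 4(c), $\mathfrak a$ decays exponentially, so (6.2) is bounded. With Proposition 8 and (4.6), this proves the upper bound in Theorem 2(b).

In general we need more information. Let $\zeta(\rho)\in SM$ be the projection of $\dot\gamma(\rho)$. The next lemma is an approximate version of the Fine–Wilf periodicity argument.

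**Lemma 9.** *There is $\ell\in[100,2T]$ such that $d(\zeta(\ell),\zeta(0))\lessapprox\varepsilon$ and $\operatorname{dist}(\ell_\alpha,\ell\mathbb Z)\lessapprox\varepsilon$ for all $\alpha\in\mathcal T$.*

*Proof.* For $0\le l\le2T$, put
$$E(l)=\sup_{0\le\rho\le4T-l}d(\zeta(\rho),\zeta(\rho+l)).$$
Then $E(l)\ge l$ for $l\le100$. By (6.1), $E(|\ell_\alpha|)\le\varepsilon_0$ for all $\alpha\in\mathcal T$, with $\varepsilon_0\lessapprox\varepsilon$. For $l\le l'$ we have
$$E(l'-l)\le E(l)+E(l').$$
To see this, pass from $\rho$ to $\rho+l'-l$ through $\rho+l'$ if $\rho\le2T$, and through $\rho-l$ otherwise.

Start with $\ell$ equal to one of the $|\ell_\alpha|$. Suppose that at stage $j\ge0$ we have $\ell\ge100$ and $E(\ell)\le T^j\varepsilon_0$. By repeated subtraction, each $l_\alpha=\operatorname{dist}(\ell_\alpha,\ell\mathbb Z)$ satisfies $E(l_\alpha)\le T^{j+1}\varepsilon_0$. If some $l_\alpha\ge100$, replace $\ell$ by $l_\alpha\le\ell/2$ and continue.

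The process stops after $O(\log T)$ stages, and $T^{O(\log T)}\lessapprox1$. At the last stage every $l_\alpha$ is less than $100$, so $l_\alpha\le E(l_\alpha)\lessapprox\varepsilon$. ∎

Put $a_k=\mathfrak a(k\ell)$. By (6.2) and Lemmas 9 and 4(b),
$$\|\mathcal K_{\mathcal T}\|_{p'\to p}\le C\sum_{1\le k\le3T/\ell}a_k+o(1),\qquad\sum_{k\ge1}a_k^4\le C.\tag{6.3}$$

Let $F$ be the map $\Phi_\ell$ in normal coordinates on $SM$ centered at $\zeta(0)$. It is defined on the ball $\mathcal D=\{|X|\le\varepsilon^{1/4}\}$. Its derivatives are $\lessapprox1$, and $|F(0)|\lessapprox\varepsilon$. Put
$$L=DF(0),\qquad\nu=\max\{0,\ \log(\text{spectral radius of }L)\}.$$
Then $\nu\le C\ell$.

**Lemma 10.** *Let $K$ be a positive integer with $K\le T^4$ and $\nu K\le CT$. Then the derivatives of $\Phi_r$ of each fixed order are $\lessapprox1$ on the $\varepsilon^{1/3}$-ball about $\zeta(0)$, for $0\le r\le(K+1)\ell$. Moreover,*
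$$a_k\le Ce^{-\nu k/2}\qquad(1\le k\le K).$$

*Proof.* The matrix $L$ has size at most $5$. Triangularize it unitarily, and expand $L^k$ in the diagonal and strictly triangular parts. Words with five or more strictly triangular factors vanish, so
$$\|L^k\|\le C(1+k\|L\|)^4e^{\nu k}.$$
Define a norm by
$$|X|_*=\sum_{k\ge0}e^{-k(\nu+1/K)}|L^kX|.$$
Then $|X|\le|X|_*\lessapprox|X|$ and $\|L\|_*\le e^{\nu+1/K}$.

On $\mathcal D$ the difference $DF-L$ is negligible, so $\|DF\|_*\le e^{\nu+2/K}$ there. Hence every product of at most $K$ values of $DF$ on $\mathcal D$ has norm $\lessapprox1$. Also, on $\mathcal D$,
$$|F(X)|_*\le e^{\nu+2/K}|X|_*+|F(0)|_* .$$
By induction, if $|X|\le\varepsilon^{1/3}$ and $k\le K$, then $|F^k(X)|\lessapprox\varepsilon^{1/3}$. In particular the orbit stays in $\mathcal D$, and $\|DF^k(X)\|\lessapprox1$.

For $j\ge2$, the chain rule gives
$$D^jF^{k+1}=(DF\circ F^k)\,D^jF^k+\mathcal R_{j,k}.$$
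Here $\mathcal R_{j,k}$ is a polynomial in derivatives of $F$ and in derivatives of $F^k$ of order less than $j$. Solve this linear recursion in $k$ using the bound on products. Induction on $j$ gives $\|D^jF^k\|\lessapprox1$. Composing with $\Phi_{r-k\ell}$, where $0\le r-k\ell\le\ell$, proves the first assertion.

By telescoping, $DF^k(0)-L^k$ is negligible. If $\nu>0$, then $\|L^k\|\ge e^{\nu k}$, so $\|D\Phi_{k\ell}(\zeta(0))\|\ge C^{-1}e^{\nu k}$. Now apply Lemma 4(c). If $\nu=0$, use $a_k\le C$. ∎

## 7. Proof of Theorem 1

Suppose first that $\nu\ge1$. Apply Lemma 10 with $K=\lceil3T/\ell\rceil$, which is allowed because $\nu\le C\ell$ and $\ell\le2T$. By (6.3), $\mathcal K_{\mathcal T}$ is bounded. Proposition 8 and (4.6) then give the theorem.

Suppose now that $\nu<1$. Put
$$K=\lfloor\min(T^4,T/\nu)\rfloor,$$
with $T/0=\infty$. We claim that
$$\frac1K\Big(1+\sum_{k=1}^Ka_k\Big)\le\frac CT.\tag{7.1}$$
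If $T^4\le T/\nu$, then (6.3) and Hölder's inequality give $\sum_{k\le K}a_k\le CK^{3/4}$. Otherwise Lemma 10 gives $\sum_{k\le K}a_k\le C/\nu$. Either bound yields (7.1).

**Frequency decomposition.** Fix a real $q_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Put $q(z)=q_0((z-1)/\varepsilon)$ and
$$Q_\pm=q(\mp i\partial_t/\lambda),\qquad Q_0=1-Q_+-Q_- .$$
The kernels of $Q_\pm$ have bounded $L^1$ norm, so (4.6) applies to $Q_0$. For $b\in C^1_c((0,1))$ and real $\phi\in C^2(\mathbb R)$,
$$\big\|Q_\pm(be^{i\lambda\phi})-q(\pm\phi')be^{i\lambda\phi}\big\|_p\le C\lambda^{-1}\varepsilon^{-2}\|b\|_{C^1}(1+\|\phi''\|_\infty).\tag{7.2}$$
Indeed, $Q_\pm h(t)=\int\check q(y)h(t\mp y/\lambda)dy$, and $\int(|y|+y^2)|\check q|\le C\varepsilon^{-2}$. Taylor's formula then gives (7.2). When we apply it, the phase is extended smoothly from a neighborhood of the support of $b$.

**The part $Q_0$.** For $\alpha\in\mathcal T$, we have
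$$1-|\partial_td_\alpha|\le|v|^2\le\varepsilon$$
on the whole square. By (7.2), $Q_0\mathcal K_{\mathcal T}$ is negligible. Proposition 8 and (4.6) give
$$\|Q_0Re_\lambda\|_p^2\le C\Lambda/T.\tag{7.3}$$

**The parts $Q_\pm$.** Let $\mathcal B=SR^*Q_+$. Then
$$Q_+Re_\lambda=\frac1K\sum_{k=0}^{K-1}\mathcal B^*U(k\ell)e_\lambda .$$
The $TT^*$ identity gives
$$\|Q_+Re_\lambda\|_p^2\le\frac2K\sum_{k=0}^{K-1}\|\mathcal B^*U(k\ell)\mathcal B\|_{p'\to p}.\tag{7.4}$$
The term $k=0$ is at most $C\Lambda$, by (4.1).

For the other terms, let $\|f\|_{p'}=1$. Insert (4.2) into
$$\mathcal Bf=\int(Q_+f)(s)\,\varphi(s)\,S\delta_{\gamma(s)}\,ds .$$
The transpose of $Q_+$ is $Q_-$, and $-\partial_sd(\gamma(s),y)=\langle\dot\gamma(s),\omega\rangle$. So (7.2), applied for each fixed $y$, gives
$$\mathcal Bf=\Lambda\int f(s)\varphi(s)W_{\gamma(s)}[b_s]\,ds+O_{L^2}(\Lambda\lambda^{-1}\varepsilon^{-2}),$$
where
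$$b_s(r,\omega)=\beta_{\gamma(s)}(r,\omega)\,q(\langle\dot\gamma(s),\omega\rangle).$$

We have $|b_s|\le C$ and $\|b_s\|_{C^4}\le C\varepsilon^{-4}$. Also $b_s$ is supported in the cap $|\omega-\dot\gamma(s)|\le2\varepsilon^{1/2}$. The flow $\Phi_{-s}$ carries this cap into the ball of Lemma 10. Hence Lemma 5 applies with $\tau_0=K\ell\le2T^5$. By (4.1), for $1\le k<K$,
$$RS^*U(k\ell)\mathcal Bf=\Lambda\iint f(s)\varphi(s)\psi(\tau)\,RW_{\gamma(s)}[b_s^{\,k\ell-\tau}]\,d\tau\,ds+O_{L^p}\big(e^{CT}\Lambda\lambda^{-1/2}\varepsilon^{-4}\big).$$

On the support of $b_s^{\,k\ell-\tau}$ we have $|r-k\ell|\le2$. By Lemma 10, the point $y=\exp_{\gamma(s)}(r\omega)$ is at distance $\lessapprox\varepsilon^{1/2}$ from $\gamma(s+r)$. So the support in $\tilde M$ has diameter at most $5$, and at most one term of the sum over $\Gamma$ is nonzero at any point. By Lemmas 10 and 4(b), on this support
$$a(\gamma(s),y)\le a(\gamma(s),\gamma(s+r))+Ce^{CT}\varepsilon^{1/2}\le Ca_k+Ce^{CT}\varepsilon^{1/2}.$$
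Taking absolute values, we obtain
$$\|\mathcal B^*U(k\ell)\mathcal B\|_{p'\to p}\le C\Lambda\big(a_k+e^{CT}\varepsilon^{1/2}\big).$$

Now (7.4) and (7.1) give $\|Q_+Re_\lambda\|_p^2\le C\Lambda/T$. The same bound holds for $Q_-Re_\lambda=\overline{Q_+R\bar e_\lambda}$, since $\bar e_\lambda$ is also an eigenfunction. Together with (7.3), this proves Theorem 1. ∎

## 8. Optimality and the tube estimate

*Optimality in Theorem 2.* Suppose that the bound held with little-$o$. The interval $[2^j,2^{j+1}]$ is covered by $O(j2^j)$ logarithmic windows. Orthogonality and Cauchy–Schwarz would then give
$$\|\mathbf 1_{[2^j,2^{j+1})}(P)\|_{L^2(M)\to L^p(\gamma)}=o(2^{j(n+1)/4}).$$
Let $u_N$ be an $L^2$-normalized bump function of radius $1/N$, centered on $\gamma$. Then $\|\Delta u_N\|_2\le CN^2$, and
$$\|u_N\|_{L^p(\gamma)}\ge C^{-1}N^{n/2-1/p}=C^{-1}N^{(n+1)/4}.$$
On the other hand, summing the dyadic bounds gives
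$$\|u_N\|_{L^p(\gamma)}\le C+\sum_{j\ge1}o(2^{j(n+1)/4})\min(1,N^22^{-2j})=o(N^{(n+1)/4}).$$
This is a contradiction. ∎

*Proof of Corollary 3.* Cover the tube by boundedly many short pieces. Each piece lies in a region swept out, with bounded Jacobian, by short geodesics starting from a transversal disc of radius $C\lambda^{-1/2}$. The disc has measure at most $C/\Lambda$. By Theorem 1 and Hölder's inequality, the integral of $|e_\lambda|^2$ along each of these geodesics is at most $C\Lambda/\log\lambda$. Integrating over the disc gives the result. ∎
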